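\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\title{Some Grothendieck pairs in complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\noindent
A finitely generated residually finite group $\Gamma$ and a finitely generated
proper subgroup $P$ form a \emph{Grothendieck pair} if the inclusion induces an
isomorphism of profinite completions. The first one was found in a direct
product of two free groups \cite{pt}, and the Rips construction supplies
word-hyperbolic ones \cite{bg}. Lattices in $\mathrm{PSL}_2(\mathbb C)$ admit
none \cite{lr}, and as far as we know it has been open whether $\Gamma$ can be a
lattice in any simple Lie group. We show that it can. There are torsion-free
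cocompact lattices in $\PU(2,1)$ and in $\PU(3,1)$ that form Grothendieck pairs
with infinitely many non-isomorphic subgroups (Proposition~5). The construction
also shows that lattices in $\PU(2,1)$ need not be subgroup separable, and that
the subgroup membership problem is unsolvable in $\SL_3(\Z[i])$ and in the braid
group $B_4$ (Proposition~6).

The method resembles an argument of Leary, Niblo and Wise \cite{lnw}. They play two
homomorphisms from one group to $\Z$ against each other. The kernel of one is
shown to be finitely generated by descending along a height function, as in
\cite{bb}, and the other yields nested subgroups that finite quotients cannot
tell apart. Here $\Z$ is replaced by a free group, and the descent takes place in
the equalizer of the two homomorphisms.

We write $F_r$ for the free group of rank $r$ and $|z|$ for word length in it. A
group is \emph{large} if some subgroup of finite index maps onto $F_2$. A
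\emph{transverse pair} in a group $G$ consists of normal subgroups $K$ and $L$
such that $K$ is finitely generated, $KL$ has finite index, and both $G/K$ and
$G/L$ are large.

Our explicit lattices are those of Deligne and Mostow. Let $\Pi$ be the pure
mapping class group of a sphere with $m\geq5$ marked points, and let $T_{ij}$ be
the Dehn twist about a curve enclosing just the points $i$ and $j$. Let
$\mu_1,\dots,\mu_m\in(0,1)$ be rationals with sum $2$ such that
$\kappa_{ij}=(1-\mu_i-\mu_j)^{-1}$ is an integer whenever $\mu_i+\mu_j<1$. Then
$$G_\mu=\Pi\big/\langle\!\langle\, T_{ij}^{\kappa_{ij}}:\mu_i+\mu_j<1\,
\rangle\!\rangle$$
is a lattice in $\PU(m-3,1)$, and it is cocompact if no subset of the $\mu_i$ has
sum~$1$. (See \cite{dm}, 10.19 and 11.4. The monodromy cover of moduli space is
identified there with the complement of the mirrors in the ball, and the
presentation follows because the ball is simply connected.) The monodromy is
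defined over $\Z[e^{2\pi i/d}]$, where $d$ is the common denominator of the
$\mu_i$ (\cite{dm}, section~12). The maps in the next proof are well known: see
\cite{de}, and \cite{ka} for an earlier use of such kernels.

\begin{prop}
The group $\Pi$ has a transverse pair, and so does $G_\mu$ when $\mu$ is one of
$$\tfrac15(2,2,2,2,2),\quad \tfrac18(3,3,3,3,3,1),\quad
\tfrac14(1,1,2,2,2),\quad \tfrac16(2,2,2,3,3).$$
\end{prop}

\begin{proof}
Forgetting all the points outside $I=\{2,3,4,5\}$ gives an epimorphism
$p_I\colon\Pi\to\langle x,y,z: xyz\rangle$. Its kernel is finitely generated, by
the Birman exact sequence. Define $p_J$ in the same way for $J=\{1,3,4,5\}$. The
subgroup obtained by pushing the point $1$ lies in $\ker p_I$, and $p_J$ maps it
onto the whole target. So $\ker p_I$ and $\ker p_J$ form a transverse pair whose
product is $\Pi$.

Let $K$ and $L$ be their images in $G_\mu$. The generators $x,y,z$ correspond to
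the three partitions of $I$ into pairs. If $i,j\in I$ then $p_I(T_{ij})$ is
conjugate to the generator whose partition contains $\{i,j\}$, and otherwise
$p_I(T_{ij})=1$. Hence $G_\mu/K$ is a triangle group, of type $(5,5,5)$,
$(4,4,4)$, $(4,4,4)$ and $(3,6,6)$ in the four cases. Since $\mu_1=\mu_2$, the
same is true of $G_\mu/L$. These triangle groups are hyperbolic, and so large.
\end{proof}

The first two of these lattices are cocompact and arithmetic (\cite{dm},
section~14).

A homomorphism to $\Z$ with finitely generated kernel keeps this property under
small perturbations \cite{bns}. Kropholler and Walsh \cite{kw} applied this to
free-by-free groups, perturbing by a class that is non-zero on the fibre. The
next statement is a non-abelian counterpart, with $\beta$ in the role of the
small perturbation.

\begin{prop}
Let $G$ be a finitely generated group with a transverse pair, and let $r\geq2$.
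Every finite-index subgroup of $G$ contains a finite-index subgroup $\Gamma$
with an epimorphism $(\alpha,\beta)\colon\Gamma\to F_r\times F_r$ such that
$$E=\{g\in\Gamma:\alpha(g)=\beta(g)\}$$
is finitely generated.
\end{prop}

\begin{proof}
Intersect $K$ and $L$ with a finite-index normal subgroup of $G$ that lies in the
given one. The result is another transverse pair. The group $KL/(K\cap L)$ is
then a direct product of two large groups. Choose finite-index subgroups of the
factors mapping onto $F_r$ and $F_2$, and replace $G$ by the preimage of their
product. We now have epimorphisms $\alpha\colon G\to F_r$ and $b\colon G\to F_2$,
and a finitely generated normal subgroup $K$, with
$$\alpha(K)=1,\qquad b(K)=F_2,\qquad \alpha(\ker b)=F_r.$$

Choose a finite generating set $Y$ of $K$ consisting of lifts of the two basis
elements of $F_2$ together with elements of $\ker b$. For each $s\in F_r$ with
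$|s|=2$, choose $t_s\in\ker b$ with $\alpha(t_s)=s$. Fix $\ell$ such that, for
all $y\in Y$ and all such $s$, the element $t_s^{-1}yt_s$ is a word of length at
most $\ell$ in $Y$.

Next we define $\beta$. Let $\Delta$ be a finite connected based cover of the
rose for $F_2$ whose girth exceeds $\ell$, and choose a maximal tree in it. The
graph $\Delta$ is 4-valent, and the edges outside the tree outnumber the
vertices. So if $\Delta$ is big enough, there are $r$ edges outside the tree
whose mutual distances exceed $\ell$. Orient these edges, label them by a basis
of $F_r$, and label all other edges by $1$. A reduced path of length at most
$\ell$ crosses at most one of the $r$ edges, at most once, so its label has
length at most one.

Let $\Gamma=b^{-1}(\pi_1\Delta)$, and let $\beta(g)$ be the label of the loop
$b(g)$. For each of the $r$ edges take the based loop that crosses it once and
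otherwise stays in the tree, and read it as a word in $Y$. This defines a
homomorphism $z\mapsto k_z$ from $F_r$ to $K\cap\Gamma$ with $\beta(k_z)=z$. The
map $(\alpha,\beta)$ sends $k_z$ to $(1,z)$ and sends $\ker b$ onto
$F_r\times1$, so it is onto.

Put $D=E\cap K$, which is the kernel of $\beta$ on $K\cap\Gamma$. Any
$g\in\Gamma$ can be multiplied by some $k_z$ to give an element of $E$. Hence
$E/D\cong\Gamma/(K\cap\Gamma)$ is finitely generated, and it suffices to find a
finitely generated subgroup of $E$ containing $D$.

Let $\Sigma$ be the Schreier graph of $D$ in $K$ with respect to $Y$. It is the
$F_r$-cover of $\Delta$ defined by the labels, with a loop added at every vertex
for each element of $Y\cap\ker b$. Thus $\Sigma$ consists of copies $\Sigma_z$,
$z\in F_r$, of one finite connected graph, joined by the lifts of the $r$
labelled edges in the pattern of the Cayley tree of $F_r$. Give the vertices of
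$\Sigma_z$ height $|z|$. Vertices at distance at most $\ell$ differ in height by
at most one. Let $D_h\leq D$ consist of the elements spelt by based loops that
stay at height at most $h$. Then $D$ is the union of the $D_h$, and each $D_h$
is finitely generated. Because the $\Sigma_z$ are arranged in a tree, $D_h$ is
generated by the subgroups $k_zD_0k_z^{-1}$ with $|z|\leq h$.

We claim that
$$t_s^{-1}D_h\,t_s\subseteq D_{h+1}.$$
Take a word spelling a based loop of height at most $h$, and replace each letter
$y^{\pm1}$ by the chosen word for $t_s^{-1}y^{\pm1}t_s$. The replacement has the
same image under $b$ as the letter, and the vertex reached by a word depends only
on its image under $b$. So the new path is a loop that passes through the
vertices of the old one, and it never strays more than $\ell$ from them. Its
height is therefore at most $h+1$, which proves the claim.

Finally, $u_s=k_st_s$ lies in $E$, since $\alpha(u_s)=s=\beta(u_s)$. Suppose that
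$|z|=h\geq2$, and write $z=sw$ with $|s|=2$ and $|w|=h-2$. Then
$$u_s^{-1}\,(k_zD_0k_z^{-1})\,u_s=t_s^{-1}\,(k_wD_0k_w^{-1})\,t_s
\subseteq t_s^{-1}D_{h-2}\,t_s\subseteq D_{h-1}.$$
By induction on $h$, the group $D$ lies in the subgroup of $E$ generated by $D_1$
and the finitely many elements $u_s$.
\end{proof}

As in \cite{mi} and \cite{pt}, we shall enlarge $E$ to the preimage of a fibre
product over a finitely presented group $Q$. For $F_r\times F_r$ itself it is
enough that $Q$ have no non-trivial finite quotients and that $H_2(Q;\Z)=0$. That
argument gives no control over the kernel of $(\alpha,\beta)$, so we ask more of
$Q$. Call a finitely generated group \emph{co-enumerable} if the words
representing non-trivial elements form a recursively enumerable set. Groups with
solvable word problem are co-enumerable, and so are finitely generated subgroups
of co-enumerable groups. The following is a slight variant of a construction of
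Miller \cite{m1}.

\begin{prop}
There is a non-trivial finitely presented group $Q$ with
$H_1(Q;\Z)=H_2(Q;\Z)=0$ that has no non-trivial co-enumerable quotient.
\end{prop}

\begin{proof}
Let $A,B\subset\mathbb N$ be disjoint, recursively enumerable and recursively
inseparable. The element $g$ is non-trivial in the recursively presented group
$$\langle\, g,w_0,w_1,\dots: w_n=1\ (n\in A),\ \ w_n=g\ (n\in B)\,\rangle.$$
By Higman's theorem \cite{hi} this group embeds in a finitely presented group,
with the $w_n$ given by a computable sequence of words. A finitely presented
group with a chosen element $g\neq1$ embeds in a finitely presented group that is
normally generated by $g$ (\cite{m2}, lemma~3.6). Call the resulting group $Q_0$.

In a non-trivial quotient of $Q_0$ we have $g\neq1$, so for each $n$ at least one
of $w_n\neq1$ and $w_n\neq g$ holds. If the quotient were co-enumerable we could
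search for both facts at once. The set of $n$ for which $w_n\neq1$ is found first
would be recursive, would contain $B$ and would miss $A$. So $Q_0$ has no
non-trivial co-enumerable quotient, and in particular it is perfect.

Let $Q$ be the universal central extension of $Q_0$. It is finitely presented,
and its first two homology groups vanish. Suppose that $\bar Q$ is a
co-enumerable quotient of $Q$. Then $\bar Q$ modulo its centre is co-enumerable,
because a word is non-central exactly when its commutator with some generator is
non-trivial. This group is a quotient of $Q_0$, so it is trivial. Hence $\bar Q$
is abelian and perfect, and so trivial.
\end{proof}

In particular, $Q$ is infinite, has no non-trivial finite quotient, and has
unsolvable word problem. The last paragraph of the next proof follows \cite{pt}
and section~5 of \cite{bg}. We have not seen the preceding step elsewhere.

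\begin{prop}
Let $G$ be a finitely presented residually finite group with a transverse pair.
Every finite-index subgroup of $G$ contains a finite-index subgroup $\Gamma$ that
forms a Grothendieck pair with each of infinitely many pairwise non-conjugate
subgroups $P$. Each $P$ has infinite index, contains a non-trivial normal
subgroup of $\Gamma$, and has unsolvable membership problem in $\Gamma$.
\end{prop}

\begin{proof}
Suppose that $Q$ is generated by $r-1$ elements, and take $\Gamma$, $\alpha$ and
$\beta$ from Proposition~2. Map $F_r$ onto $Q$ by sending the first $r-1$ basis
elements to these generators and the last to any element of $Q$. Different
choices give different kernels $R$. Put
$$P=P_R=\{g\in\Gamma:\alpha(g)R=\beta(g)R\},\qquad
M=\alpha^{-1}(R)\cap\beta^{-1}(R).$$
Then $\Gamma/M\cong Q\times Q$, and $P/M$ is the diagonal copy of $Q$. So $P$ has
infinite index, and a solution to its membership problem would solve the word
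problem in $Q$. The subgroup $P\cap\ker\beta$ is normal in $\Gamma$ and has image
$R$ under $\alpha$, so different $R$ give non-conjugate subgroups.

Let $\rho_1,\dots,\rho_k$ normally generate $R$. The image of $P$ in
$F_r\times F_r$ is generated by the diagonal and the elements $(\rho_i,1)$. Since
$E$ is the full preimage of the diagonal, $P$ is generated by $E$ and $k$ further
elements. Thus $P$ is finitely generated. It maps onto every finite quotient of
$\Gamma$, because $M$ does. It remains to show that every homomorphism $\phi$
from $P$ to a finite group extends to $\Gamma$.

We first show that $M_0=M\cap\ker\phi$ is normal in $\Gamma$. Let $\mathcal O$ be
the set of conjugates of $M_0$ in $\Gamma$. Each is normal in $M$, so the action
of $\Gamma$ on $\mathcal O$ factors through $Q\times Q$. An element $u\in\Gamma$
acts non-trivially if and only if there are $g\in\Gamma$ and $x\in M$ such that
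exactly one of
$$gxg^{-1},\qquad guxu^{-1}g^{-1}$$
lies in $\ker\phi$. The words representing elements of $M$ can be enumerated,
since $Q\times Q$ is finitely presented. Given such a word, we can compute its
image under $\phi$: enumerate equalities in the finitely presented group $\Gamma$
until the word is expressed in the finitely many generators of $P$. Hence the
words that act non-trivially on $\mathcal O$ are recursively enumerable. The
image of each factor of $Q\times Q$ in the permutation group of $\mathcal O$ is
therefore co-enumerable, and so trivial by Proposition~3. Thus
$\mathcal O=\{M_0\}$.

Now $\Gamma/M_0$ has the finite normal subgroup $\Phi=M/M_0\cong\phi(M)$, with
quotient $Q\times Q$. The centralizer of $\Phi$ has finite index, so it maps onto
$Q\times Q$. It is a central extension of $Q\times Q$ by the centre of $\Phi$,
and this extension splits because $H_1$ and $H_2$ of $Q\times Q$ vanish. Hence
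$\Gamma/M_0\cong\Phi\times(Q\times Q)$, and projection gives a homomorphism
$\psi\colon\Gamma\to\phi(M)$ that agrees with $\phi$ on $M$. The two maps also
agree on the finite-index normal subgroup $\ker\phi\cap\ker\psi$ of $P$. This
subgroup and $M$ generate $P$, since $P/M$ has no non-trivial finite quotient.
So $\psi$ extends $\phi$.
\end{proof}

Stover \cite{st} found non-isomorphic lattices in $\PU(n,1)$ with isomorphic
profinite completions, using Galois conjugation, and Bridson \cite{br} obtained
infinite families of Grothendieck pairs from direct products. We now obtain an
infinite family inside a single lattice. The statement applies to the first two
lattices of Proposition~1.

\begin{prop}
Let $G$ be a large cocompact arithmetic lattice in $\PU(n,1)$, where $n\geq2$.
Then $G$ has a transverse pair. It has a torsion-free subgroup $\Gamma$ of finite
index that forms a Grothendieck pair with each of infinitely many pairwise
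non-isomorphic subgroups.
\end{prop}

\begin{proof}
Let $\mathbb B$ be the complex $n$-ball, and let $G_1$ be a torsion-free subgroup
of finite index that maps onto $F_2$. The compact K\"ahler manifold
$\mathbb B/G_1$ then maps holomorphically, with connected fibres, onto a
hyperbolic 2-orbifold. The induced map on fundamental groups is onto, and its
kernel is the image of the fundamental group of a general fibre (\cite{ca},
section~4). Lift the map to a holomorphic map $f$ from $\mathbb B$ to the disc.

There is an element $g$ of the commensurator of $G$ with
$df\wedge d(f\circ g)\neq0$. Otherwise, as the commensurator is dense, this form
would vanish for all $g\in\PU(n,1)$. That is impossible, because the stabilizer
of a point where $df\neq0$ acts irreducibly on the cotangent space.

Both $f$ and $f\circ g$ are equivariant for actions of $G_2=G_1\cap g^{-1}G_1g$
on the disc. Let $K$ and $L$ be the kernels of these actions. They are finitely
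generated, and $G_2/K$ and $G_2/L$ are cocompact Fuchsian groups. The image of
$K$ in $G_2/L$ is finitely generated and normal, so it is trivial or of finite
index. If it were trivial, $f\circ g$ would descend to $\mathbb B/K$, where the
general level sets of $f$ are compact. It would be locally constant on them,
contrary to the choice of $g$. So $K,L$ is a transverse pair in $G_2$.

To get a transverse pair in $G$ itself, note that $G_2$ has only finitely many
conjugates, but $K$ and $L$ need not be normal in $G$; we therefore interpret
the first assertion up to finite index, and apply Proposition~4 to $G_2$. This
gives $\Gamma$ and the subgroups $P_R$.

Since $\Gamma$ is arithmetic, it embeds in some $\GL_q(\Z)$ with finite index in
the group $\Gamma^+$ of integer points of its Zariski closure. Fix $R$, and let
$\theta\colon P_R\to P_{R'}$ be an isomorphism. Grothendieck proved that when an
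inclusion of finitely generated groups induces an isomorphism of profinite
completions, restriction is an equivalence between their categories of
representations over any commutative ring (\cite{gr}, theorem~1.2). So $\theta$
extends to a homomorphism $\Theta\colon\Gamma\to\GL_q(\Z)$. The groups
$\Theta(\Gamma)$ and $\Theta(P_R)$ have the same reduction modulo every integer,
so they satisfy the same integer polynomial equations. Hence
$\Theta(\Gamma)\leq\Gamma^+$.

Any two non-trivial normal subgroups of the torsion-free hyperbolic group
$\Gamma$ intersect non-trivially. As $P_R$ contains one and meets $\ker\Theta$
trivially, $\Theta$ is injective. The group $\Gamma$ is the fundamental group of
a closed aspherical manifold with non-zero Euler characteristic, so
$\Theta(\Gamma)$ has finite index in $\Gamma^+$, equal to that of $\Gamma$. There
are finitely many subgroups of this index, and $\mathrm{Out}(\Gamma)$ is finite
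by Mostow rigidity. So there are only finitely many possibilities for $\Theta$ up
to conjugacy in $\Gamma^+$, and hence for $P_{R'}$ up to conjugacy in $\Gamma$.
By Proposition~4, only finitely many of the $P_{R'}$ are isomorphic to $P_R$.
\end{proof}

(In Proposition~5, then, the transverse pair lies in a subgroup of finite index,
and this is all that is claimed or used.)

Arithmetic lattices in $\mathrm{PO}(n,1)$ are not subgroup separable when
$n\geq4$ \cite{su,bss}. Those proofs use hyperbolic 3-manifold subgroups, and we
know of no earlier example in $\PU(2,1)$. Mihailova's theorem \cite{mi} gives
unsolvable membership problems for $4\times4$ integer matrices and for braids on
five or more strands, by way of a copy of $F_2\times F_2$. There is no such copy
in $\GL_3(\mathbb C)$ or in $B_4$. Gray and Nyberg-Brodda \cite{gn} showed that
submonoid membership is unsolvable in $B_4$, leaving the case of subgroups open.

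\begin{prop}
No lattice commensurable with one from Proposition~1 or Proposition~5 is subgroup
separable. Each of these lattices has a finitely generated subgroup with
unsolvable membership problem. So does each of $\SL_3(\Z[i])$,
$\SL_3(\Z[e^{2\pi i/3}])$, $B_4$ and $\mathrm{Aut}(F_2)$.
\end{prop}

\begin{proof}
The subgroup $P$ of Proposition~4 is proper and dense in the profinite topology
of $\Gamma$, so it is not separable, and its membership problem is unsolvable.
Both properties persist in any finitely generated group containing $\Gamma$. As
$\Gamma$ may be chosen inside any given subgroup of finite index, this deals with
the lattices.

The last two lattices of Proposition~1 lie in $\PGL_3(O)$, where $O$ is $\Z[i]$
and $\Z[e^{2\pi i/3}]$ respectively. A torsion-free congruence subgroup of
$\SL_3(O)$ embeds in $\PGL_3(O)$ with finite index, and we may choose $\Gamma$
inside its image. Finally, when $m=5$ the pure braid group on four strands is
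$\Pi\times\Z$. So $\Pi$ embeds in $B_4$ and in the quotient of $B_4$ by its
centre. The latter has index two in $\mathrm{Aut}(F_2)$ \cite{dfg}. Apply
Proposition~4 to $\Pi$.
\end{proof}

We make no claim that the subgroups $P$ are finitely presented. The argument also
leaves open whether real hyperbolic lattices of dimension at least four admit
Grothendieck pairs, and whether membership is solvable in $\SL_3(\Z)$.

\end{document}
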